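\documentclass[10pt, a4paper, reqno, oneside]{amsart}

\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage{fullpage}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmint}{Theorem}
\renewcommand{\thethmint}{\Alph{thmint}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fU}{\mathsf{U}}
\newcommand{\w}{\omega}
\newcommand{\W}{\Omega}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
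\newcommand{\p}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ddb}{\mathrm{i}\partial\bar\partial}
\newcommand{\scal}{\operatorname{scal}^{\rm Ch}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\osc}{osc}

\title[On metrics of constant Chern-scalar curvature]{On Gauduchon and balanced metrics of constant Chern-scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Gauduchon class on a compact complex manifold of dimension $m\geq2$ contains non-K\"ahler Gauduchon metrics of constant Chern-scalar curvature. For $m\geq3$, every balanced class contains balanced metrics with the same property. The method also yields the Calabi-Yau theorem for balanced metrics on any compact balanced manifold. Furthermore, we show that every complex manifold of dimension $m\geq2$, compact or not, carries a complete non-K\"ahler metric of constant Chern-scalar curvature.
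\end{abstract}

\maketitle

\section{Introduction}

Every compact Riemann surface has a Hermitian metric of constant curvature. In higher dimension, K\"ahler metrics of constant scalar curvature are obstructed, already on the blow-up of $\bC\bP^2$ at one point. It is then natural to ask whether any obstruction survives for Hermitian metrics, when the scalar curvature is computed with the Chern connection.

Angella, Calamai and Spotti \cite{ACS} studied this question inside a conformal class. They solved it when the Gauduchon degree of the class is non-positive, and they conjectured that a solution always exists. This {\em Chern-Yamabe conjecture} has just been disproved by Chen and Wang \cite{chen-wang}, with a conformal class of positive degree on a Hopf surface. In positive degree, the existence results that we know concern special manifolds or special classes. Koca and Lejmi \cite{koca-lejmi} treated the Hirzebruch surfaces. Angella and Pediconi \cite[Theorem D]{AP} treated the B\'erard-Bergery standard cohomogeneity one manifolds, which form four families of bundles, two compact and two non-compact, over the irreducible compact Hermitian symmetric spaces.

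A finer problem, proposed in the Introduction of \cite{ACS}, is to ask for a cohomological condition at the same time. A Hermitian metric $\w$ in complex dimension $m$ is called {\em Gauduchon} if $\p\bp\w^{m-1}=0$, and {\em balanced} if ${\rm d}\w^{m-1}=0$. On a compact manifold, each conformal class contains exactly one Gauduchon metric up to scaling \cite{gauduchon}, so no conformal freedom is left. The ansatz of \cite{koca-lejmi, AP} does not help either, since in the presence of singular orbits its only Gauduchon metrics are K\"ahler \cite[Theorem B]{AP}. Balanced solutions have been obtained by Fusi and Giusti \cite{fusi-giusti} on blow-ups of Chern-Ricci flat balanced manifolds. \smallskip

In this note, we solve the finer problem on all compact complex manifolds and in all cohomology classes. Manifolds are assumed to be connected, and metrics and volume forms to be smooth. We set
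$$
\cE \coloneqq \begin{cases}
\{\ddb\beta : \beta \text{ is a smooth real $(m{-}2,m{-}2)$-form}\} & \text{if } m\geq3 \,, \\
\{\bp\beta+\p\bar\beta : \beta \text{ is a smooth $(1,0)$-form}\} & \text{if } m=2 \,.
\end{cases}
$$
Adding an element of $\cE$ to $\w^{m-1}$ preserves the Gauduchon condition and the Aeppli class. For $m\geq3$, it also preserves the balanced condition and the Bott-Chern class.

\begin{thmint}[see Proposition \ref{prop:reduction}, Proposition \ref{prop:nonpositive} and Theorem \ref{thm:positive}] \label{thm:a}
Let $X$ be a compact complex manifold of dimension $m\geq2$, let $\w_0$ be a Gauduchon metric on $X$, and set $\Gamma\coloneqq\int_X\scal(\w_0)\,\w_0^m$. For every sufficiently small $V>0$, there is a non-K\"ahler Hermitian metric $\w$ such that
$$
\w^{m-1}-\w_0^{m-1}\in\cE \,, \qquad \int_X\w^m=V \,, \qquad \scal(\w)=\frac{\Gamma}{V} \,.
$$
In particular, $\w$ is Gauduchon. If $m\geq3$ and $\w_0$ is balanced, then $\w$ is balanced.
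\end{thmint}

No hypothesis is made on the sign of $\Gamma$ or on the automorphisms of $X$. A restriction on $V$ is necessary (see Remark \ref{rem:sharp}). The assumption $m\geq3$ in the last sentence is necessary too, since balanced metrics on surfaces are K\"ahler. By a theorem of Yang \cite{yang}, $X$ has a metric of positive (respectively, negative) Chern-scalar curvature if and only if $K_X$ (respectively, $K_X^{-1}$) is not pseudo-effective. Theorem \ref{thm:a} shows that such a metric can always be chosen Gauduchon and with constant Chern-scalar curvature. \smallskip

Our second result concerns the balanced version of the Calabi conjecture, raised by Fu, Wang and Wu \cite{FWW}, see also \cite[Section 4]{tosatti} and \cite[Question 1.3]{popovici}. It was known on tori \cite{FWW}, on manifolds admitting a K\"ahler metric \cite{TW} and on those admitting an astheno-K\"ahler metric \cite{STW}. We refer to \cite{george, giusti-spotti} for further partial results. We prove it in general.

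\begin{thmint}[see Section \ref{sec:proof-b}] \label{thm:b}
Let $(X,\w_0)$ be a compact Hermitian manifold of dimension $m\geq2$ and let $\W$ be a volume form with $\W<\w_0^m$ at every point. Then there is a Hermitian metric $\w$ such that
$$
\w^{m-1}-\w_0^{m-1}\in\cE \,, \qquad \w^m=\W \,.
$$
In particular, for $m\geq3$, every representative of the first Bott-Chern class is the first Chern-Ricci form of a balanced metric in any given balanced class.
\end{thmint}

When $\w_0$ is Gauduchon, this also gives a different proof of the existence of Gauduchon metrics with prescribed volume form, which is due to Sz\'ekelyhidi, Tosatti and Weinkove \cite{STW}. \smallskip

Finally, we turn to non-compact manifolds, where Yu \cite{yu-1, yu-2} has solved the conformal problem under curvature assumptions on the background metric. We obtain the following

\begin{thmint}[see Theorem \ref{thm:a} and Theorem \ref{thm:noncompact}] \label{thm:c}
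Every complex manifold of dimension $m\geq2$ admits a complete, non-K\"ahler Hermitian metric of constant Chern-scalar curvature.
\end{thmint}

Thus the existence statement of \cite[Theorem D]{AP} extends from the B\'erard-Bergery manifolds to all complex manifolds of dimension at least two. In contrast with \cite{AP}, our metrics are not explicit and we do not claim that they have any symmetry. We do not address the second-Chern-Einstein equation. \smallskip

The idea of the proof of Theorem \ref{thm:a} is to regard $\Psi=\w^{m-1}$ and $\W=\w^m$ as independent unknowns. The curvature condition becomes an equation of Liouville type for $\W$, with coefficients $\Psi$. In positive degree, we solve it by concentrating $\W$ on many small copies of $\bC\bP^m$, in the spirit of the gluing constructions of \cite{baraket-pacard, arezzo-pacard}. We then restore the algebraic relation between $\Psi$ and $\W$ by adding rapidly oscillating exact forms to $\Psi$. This device comes from convex integration \cite{nash, gromov}, and on flat tori the basic oscillation already appears in \cite{FWW}. The key point here is that each oscillation can be corrected to an exact smooth solution by means of a scalar elliptic equation, with a step size depending only on $m$. Hence finitely many steps suffice and no regularity is lost. \medskip

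The paper is organized as follows. Section \ref{sec:prel} fixes the notation. In Section \ref{sec:volume}, we construct the oscillations and prove Theorem \ref{thm:b}. In Section \ref{sec:reduction}, we reduce Theorem \ref{thm:a} to the decoupled equation, which is solved in Section \ref{sec:decoupled}. Section \ref{sec:noncompact} deals with non-compact manifolds. Appendix \ref{A} contains a computation on $\bC\bP^m$ used in Section \ref{sec:decoupled}.

\section{Preliminaries} \label{sec:prel}

In this section, we collect some standard facts and introduce the decoupled equation. Until the end of Section \ref{sec:decoupled}, $X$ is a compact complex manifold of dimension $m\geq2$.

\subsection{Forms of bidegree $(m{-}1,m{-}1)$} \hfill \par

Every positive $(m{-}1,m{-}1)$-form $\Psi$ equals $\w^{m-1}$ for a unique Hermitian metric $\w$, and we set $\vol(\Psi)\coloneqq\w^m$. Write locally $\w=\sum_j\ii\theta^j\wedge\bar\theta^j$. We identify a real $(m{-}1,m{-}1)$-form $\Theta$ with the Hermitian matrix with entries $m\,\ii\theta^j\wedge\bar\theta^k\wedge\Theta/\w^m$. Traces, determinants and inequalities of such forms refer to these matrices. The form $\Psi$ corresponds to $\Id$, and diagonalization gives
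\begin{equation} \label{eq:vol}
\vol(\Psi+\Theta)=\det(\Id+\Theta)^{\frac1{m-1}}\vol(\Psi)
\end{equation}
whenever $\Psi+\Theta>0$. We put $\Delta_\w u\coloneqq\Tr_\w\ddb u=\Tr(\ddb u\wedge\w^{m-2})$ and $|\p u|^2\coloneqq\Tr_\w(\ii\p u\wedge\bp u)$.

We write $\cD\beta\coloneqq\ddb\beta$ if $m\geq3$ and $\cD\beta\coloneqq\bp\beta+\p\bar\beta$ if $m=2$, so that $\cE$ is the image of $\cD$ on smooth forms. For $m=2$, note that $\ddb u=\cD(-\frac\ii2\p u)$ for any real function $u$. By the Stokes Theorem,
\begin{equation} \label{eq:stokes}
\int_X\alpha\wedge\cD\beta=0 \quad \text{ for any closed real $(1,1)$-form $\alpha$} \,.
\end{equation}

\subsection{The decoupled equation} \hfill \par

The Ricci form of a volume form $\W$ is $\Ric(\W)\coloneqq-\ddb\log\W$, computed in holomorphic coordinates. The first Chern-Ricci form of $\w$ is $\Ric(\w^m)$, and we normalize the Chern-scalar curvature by
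$$
\scal(\w)\,\w^m=m\Ric(\w^m)\wedge\w^{m-1} \,.
$$
This agrees with \cite{AP} up to a positive universal factor.

Let $\Psi$ be positive and $\p\bp$-closed. Its {\em degree} $\Gamma(\Psi)\coloneqq m\int_X\Ric(\W)\wedge\Psi$ does not depend on $\W$, and it is constant on $\Psi+\cE$. We will use the following standard fact (see \cite{gauduchon, ACS}):
\begin{equation} \label{eq:poisson}
m\,\ddb u\wedge\Psi=\mu \ \text{ has a solution $u$, unique up to constants, if and only if } \int_X\mu=0 \,.
\end{equation}

\begin{definition} \label{def:pair}
Let $c\in\{-1,0,1\}$. A {\em $c$-pair} $(\Psi,\W)$ consists of a smooth, positive, $\p\bp$-closed $(m{-}1,m{-}1)$-form and a volume form such that
\begin{equation} \label{eq:pair}
m\Ric(\W)\wedge\Psi=c\,\W \,.
\end{equation}
Set $\Pi u\coloneqq cu$ if $c\neq0$, and $\Pi u\coloneqq-\int_Xu\,\W$ if $c=0$. The pair is {\em non-degenerate} if the operator
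$$
\Lambda u\coloneqq\frac{m\,\ddb u\wedge\Psi}{\W}+\Pi u
$$
has trivial kernel.
\end{definition}

The operator $\Lambda$ has index zero, so it is invertible for a non-degenerate pair. Pairs with $c\leq0$ are always non-degenerate: this follows from the maximum principle if $c=-1$, and from \eqref{eq:poisson} if $c=0$. If a $c$-pair satisfies $\vol(\Psi)=\lambda\W$ for a constant $\lambda>0$, then the metric $\w$ with $\w^{m-1}=\Psi$ has $\scal(\w)=c/\lambda$.

\section{Metrics with prescribed volume form} \label{sec:volume}

In this section, we show how to decrease $\vol(\Psi)$ by a prescribed factor without changing the class of $\Psi$. Then, we prove Theorem \ref{thm:b}.

\subsection{Exact oscillations} \hfill \par

It is essential that the constants in the next statement do not depend on the metric.

\begin{prop} \label{prop:step}
There are constants $a_0,\kappa,C_0>0$, depending only on $m$, with the following property. Let $\w$ be a Hermitian metric on $X$, let $a:X\to(0,a_0]$ be smooth, and set $\cB\coloneqq\{h\in C^1(X):\sup|h|+\sup|{\rm d}h|\leq\kappa\}$. For every sufficiently large $N$, there is a continuous map $h\mapsto\Theta_N(h)$, from $\cB$ to the space of continuous real $(m{-}1,m{-}1)$-forms, such that:
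\begin{itemize}
\item[a)] $|\Theta_N(h)|\leq C_0a\leq\frac12$ and $\log\det(\Id+\Theta_N(h))=-a^2(1+h)$;
\item[b)] $\Theta_N(h)=\cD\beta$ for a form $\beta$ with $|\beta|\leq C_0/N$;
\item[c)] if $h\in C^{k,1/2}$, then $\Theta_N(h)\in C^{k,1/2}$; if $h$ is smooth, then $\Theta_N(h)\in\cE$.
\end{itemize}
\end{prop}

\begin{proof}
We denote by $\|\cdot\|_k$ the $C^{k,1/2}$ norm at the scale $1/N$, that is,
$$
\|S\|_k\coloneqq\sum_{j\leq k}N^{-j}\sup|\nabla^jS|+N^{-k-\frac12}[\nabla^kS]_{\frac12} \,.
$$
Here all the quantities are computed with $\w$, and the H\"older seminorm is taken over distances at most $1/N$. By the coefficients of a differential operator we mean those of its expression in terms of $N^{-1}\nabla$, and we measure them in $\|\cdot\|_0$.

In this proof, $C$ and $O(\cdot)$ involve constants depending only on $m$. The symbol $o(1)$ stands for a quantity that tends to zero as $N\to\infty$, at a rate that may depend on all the data. A fixed smooth tensor $S$ has $\|S\|_k=\sup|S|+o(1)$. Since $\min a>0$, dividing by a power of $a$ preserves $o(1)$. \smallskip

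\noindent{\it Step 1: the oscillation.} We can cover $X$ by open sets $U_1,\dots,U_{2m+1}$, each of which is a finite disjoint union of open sets of arbitrarily small diameter. Indeed, take a fine triangulation and let $U_j$ be the union of the open stars, in the barycentric subdivision, of the barycenters of the $(j{-}1)$-simplices. Using a multiple of a real coordinate on each small piece, we find smooth functions $\f_j:U_j\to\bR$ with
\begin{equation} \label{eq:phases}
4^j-1\leq|\p\f_j|\leq4^j+1 \,.
\end{equation}
We also find a unitary coframe $(\theta^k)$ on $U_j$ with $\theta^1=\p\f_j/|\p\f_j|$. Fix $\eta_j\in C^\infty_c(U_j)$ with $\sum_j\eta_j^2=1$.

If $m\geq3$, put $e_k\coloneqq\ii\theta^k\wedge\bar\theta^k$ and
\begin{gather*}
\beta_j\coloneqq\sqrt2\,(m{-}1)!\,|\p\f_j|^{-2}(e_2-e_3)\wedge e_4\wedge\dots\wedge e_m \,, \qquad B_j\coloneqq\ii\p\f_j\wedge\bp\f_j\wedge\beta_j \,, \\
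Pw\coloneqq-N^{-2}\,\cD\Big(w\sum_j\eta_j\cos(N\f_j)\beta_j\Big) \,.
\end{gather*}
If $m=2$, put
$$
\beta_j\coloneqq-\sqrt2\,\ii\,|\p\f_j|^{-1}\theta^2 \,, \qquad B_j\coloneqq\bp\f_j\wedge\beta_j+\p\f_j\wedge\bar\beta_j \,, \qquad Pw\coloneqq N^{-1}\,\cD\Big(w\sum_j\eta_j\sin(N\f_j)\beta_j\Big) \,.
$$
In both cases, the non-zero eigenvalues of $B_j$ are $\sqrt2$ and $-\sqrt2$, so $\Tr B_j=0$ and $\Tr B_j^2=4$. Moreover,
$$
P1=H+o(1) \,, \qquad H\coloneqq\sum_j\eta_j\cos(N\f_j)B_j \,, \qquad \Tr H=0 \,.
$$
We also set $Qw\coloneqq N^{-2}\ddb(w\,\w^{m-2})$. The operators $P$ and $Q$ have order at most two, and their coefficients are bounded by $C$ for large $N$. Furthermore, $Q1=o(1)$ and the operator $\Tr Q-N^{-2}\Delta_\w$ has coefficients $o(1)$.

Now expand
$$
\tfrac12\Tr H^2=\tfrac14\sum_{j,k}\eta_j\eta_k\Tr(B_jB_k)\big(\cos N(\f_j+\f_k)+\cos N(\f_j-\f_k)\big) \,.
$$
The terms with phase $\f_j-\f_j$ add up to $1$. Write the sum of the others as $\sum_\alpha c_\alpha\cos(N\phi_\alpha)$. By \eqref{eq:phases}, we have $|\p\phi_\alpha|\geq1$ near the support of $c_\alpha$. Hence the function $\psi\coloneqq-\sum_\alpha c_\alpha|\p\phi_\alpha|^{-2}\cos(N\phi_\alpha)$ satisfies
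\begin{equation} \label{eq:psi}
\|\psi\|_2\leq C \,, \qquad \Tr Q\psi=\tfrac12\Tr H^2-1+o(1) \,.
\end{equation}

\noindent{\it Step 2: a scalar equation.} Let $K\geq1$ be a constant to be chosen, and assume $a_0\leq1/K$. For a function $w$, set
$$
\Theta[w]\coloneqq P\big(a(1+w)\big)+Q\big(a^2\psi(1+2w)\big)+KQ(aw) \,, \qquad \cF(w)\coloneqq a^{-2}\log\det(\Id+\Theta[w]) \,.
$$
A derivative falling on $a$ produces a factor $1/N$. Therefore $\Theta[w]=\Theta[0]+Tw$, where
\begin{equation} \label{eq:T}
\Theta[0]=aH+a^2Q\psi+o(1) \,, \qquad Tw=a\big(KQw+Pw+2aQ(\psi w)\big)+T'w \,,
\end{equation}
and $T'$ has coefficients $o(1)$. Since $\log\det(\Id+\Theta)=\Tr\Theta-\frac12\Tr\Theta^2+O(|\Theta|^3)$, Equation \eqref{eq:psi} gives
\begin{equation} \label{eq:F0}
\|\cF(0)+1\|_0\leq Ca_0+o(1) \,.
\end{equation}

The linearization of $\cF$ at $0$ is $Lw=a^{-2}\Tr\big((\Id+\Theta[0])^{-1}Tw\big)$. By \eqref{eq:T} and $Ka_0\leq1$, the operator $aL-KN^{-2}\Delta_\w$ has coefficients bounded by $C+o(1)$, with $C$ independent of $K$. We fix $K=K(m)$ so large that $aL$ is uniformly elliptic. The zeroth order coefficient of $L$ is
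\begin{align*}
L1&=a^{-2}\Tr\big((\Id-aH+O(a^2))(aH+2a^2Q\psi)\big)+o(1) \\
&=2\Tr Q\psi-\Tr H^2+O(a_0)+o(1)=-2+O(a_0)+o(1) \,.
\end{align*}
Thus $L1\leq-1$, provided that $a_0$ is small in terms of $m$ and $N$ is large. By the maximum principle, $L$ is invertible and $\sup|w|\leq\sup|Lw|$. As $N\to\infty$, the rescaled balls of radius comparable to $1/N$ converge smoothly, and uniformly in the center, to Euclidean balls. Hence the interior Schauder estimates \cite[Theorem 6.2]{GT} give, for large $N$,
\begin{equation} \label{eq:L}
\|w\|_2\leq C\big(\|aLw\|_0+\sup|w|\big)\leq C\|Lw\|_0 \,.
\end{equation}

\noindent{\it Step 3: the solution.} For $\|w\|_2\leq1$, we have $\|a^{-1}\Theta[w]\|_0\leq C$, so $\cF(w)$ is defined if $a_0$ is small. The remainder $R(w)\coloneqq\cF(w)-\cF(0)-Lw$ is $a^{-2}$ times a smooth function of $\Theta[0]$ and $Tw$ which vanishes to second order in $Tw$. Since $\|a^{-1}Tw\|_0\leq C\|w\|_2$, it follows that
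$$
\|R(w)-R(w')\|_0\leq C\big(\|w\|_2+\|w'\|_2\big)\|w-w'\|_2 \,.
$$
The equation $\cF(w)=-1-h$ reads
$$
w=-L^{-1}\big(h+\cF(0)+1+R(w)\big) \,,
$$
and $\|h\|_0\leq\kappa$ for $h\in\cB$. By \eqref{eq:L}, there is $\varsigma=\varsigma(m)\in(0,1)$ such that the right-hand side is $\frac12$-Lipschitz in $w$ on the ball $\|w\|_2\leq\varsigma$. By \eqref{eq:F0}, it preserves this ball if $\kappa$ and $a_0$ are small in terms of $m$ and $N$ is large. Its fixed point $w(h)$ depends continuously on $h$, and we set $\Theta_N(h)\coloneqq\Theta[w(h)]$.

Properties (a) and (b) hold by construction. For small $a_0$, the equation is still elliptic at $w(h)\in C^{2,1/2}$. Hence $h\in C^{k,1/2}$ implies $w(h)\in C^{k+2,1/2}$ (see \cite[Lemma 17.16]{GT}), which gives (c).
\end{proof}

\subsection{Proof of Theorem \ref{thm:b}} \label{sec:proof-b} \hfill \par

The function $F\coloneqq(m-1)\log(\w_0^m/\W)$ is positive. Choose an integer $k$ such that $a\coloneqq\sqrt{F/k}\leq a_0$. By Proposition \ref{prop:step} with $h=0$ and by \eqref{eq:vol}, for any smooth positive $\Psi$ there is a smooth positive $\Psi'\in\Psi+\cE$ with $\vol(\Psi')=e^{-a^2/(m-1)}\vol(\Psi)$. Since $a_0$ depends only on $m$, we can apply this $k$ times, starting from $\w_0^{m-1}$. The resulting form $\Psi_k$ has $\vol(\Psi_k)=\W$.

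For the last assertion, every representative of the first Bott-Chern class is the Ricci form of a volume form $\W$. Multiplying $\W$ by a small constant gives $\W<\w_0^m$ and does not change $\Ric(\W)$. \qed

\begin{rem} \label{rem:sharp}
Assume that $\w_0$ is K\"ahler, with volume $V_0\coloneqq\int_X\w_0^m$. Then the volume forms of the metrics $\w$ with $\w^{m-1}\in\w_0^{m-1}+\cE$ are exactly those of total mass $V\leq V_0$.

Indeed, given $\W$ of mass $V$, Yau's Theorem \cite{yau} provides a K\"ahler metric $\w_1\in[\w_0]$ with $\w_1^m=(V_0/V)\W$. If $V<V_0$, we apply Theorem \ref{thm:b} to $\w_1$. Conversely, if $\w^m=\W$, then \eqref{eq:stokes} and the arithmetic-geometric mean inequality give, as in \cite{FWW},
$$
V_0=\int_X\w_1\wedge\w^{m-1}\geq(V_0/V)^{1/m}\,V \,.
$$
Hence $V\leq V_0$, with equality only if $\w=\w_1$. This has two consequences. First, all the K\"ahler metrics in one class modulo $\cE$ have the same volume. Second, in a K\"ahler class the equations of Theorem \ref{thm:a} have no solution for $V>V_0$, and for $V=V_0$ they ask for a K\"ahler metric of constant scalar curvature. We do not determine the optimal range of $V$ in Theorem \ref{thm:a}.
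\end{rem}

\section{Reduction to the decoupled equation} \label{sec:reduction}

In this section, we show that the oscillations of Section \ref{sec:volume} can be added while preserving Equation \eqref{eq:pair}. We fix a non-degenerate $c$-pair $(\Psi,\W)$, we compute norms with the metric determined by $\Psi$, and we set $p\coloneqq4m$. Then $W^{2,p}\subset C^{1,1/2}$, and the embedding $W^{2,p}\subset C^1$ is compact.

\subsection{The linearized operator} \hfill \par

For a continuous real $(m{-}1,m{-}1)$-form $\Theta$, set
$$
\Lambda_\Theta v\coloneqq\Lambda v+\frac{m\,\ddb v\wedge\Theta}{\W} \,, \qquad g_\Theta\coloneqq\frac{m\Ric(\W)\wedge\Theta}{\W} \,.
$$
There is $\delta=\delta(m)>0$ such that
\begin{equation} \label{eq:CZ}
\|v\|_{W^{2,p}}\leq C\big(\|\Lambda_\Theta v\|_{L^p}+\|v\|_{L^p}\big) \quad \text{ whenever } |\Theta|\leq\delta \,,
\end{equation}
where $C$ depends on the pair but not on $\Theta$. Indeed, in suitable small charts the principal coefficients of $\Lambda_\Theta$ differ from those of the Euclidean Laplacian by at most $C(m)\delta$. This difference is absorbed by the Calder\'on-Zygmund inequality, as in the proof of \cite[Theorem 9.11]{GT}.

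Let $\cS_N$ be the set of the continuous forms $\Theta=\cD\beta$ with $|\Theta|\leq\delta$ and $|\beta|\leq C_0/N$. The next lemma is an instance of compensated compactness \cite{murat}.

\begin{lemma} \label{lem:weak}
There is $C_1>0$ such that, for all large $N$ and all $\Theta\in\cS_N$, the operator $\Lambda_\Theta:W^{2,p}\to L^p$ is invertible with $\|\Lambda_\Theta^{-1}\|\leq C_1$. Moreover, $\sup_{\Theta\in\cS_N}\|\Lambda_\Theta^{-1}g_\Theta\|_{C^1}\to0$ as $N\to\infty$.
\end{lemma}

\begin{proof}
Let $N_k\to\infty$ and $\Theta_k\in\cS_{N_k}$. The forms $\Theta_k$ are bounded and tend to zero as currents, so they tend to zero weakly in $L^p$. We claim that, if $(v_k)$ is bounded in $W^{2,p}$ and $\Lambda_{\Theta_k}v_k\to0$ weakly in $L^p$, then $v_k\to0$ in $C^1$.

Any subsequence has a further subsequence which converges to some $v$, weakly in $W^{2,p}$ and strongly in $C^1$. Let $\chi$ be a smooth function. By density, \eqref{eq:stokes} applies to $\alpha=\ddb(\chi v_k)$, and so
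$$
\int_X\chi\,\ddb v_k\wedge\Theta_k=-\int_X\big(v_k\,\ddb\chi+\ii\p v_k\wedge\bp\chi+\ii\p\chi\wedge\bp v_k\big)\wedge\Theta_k \,.
$$
The form in brackets converges uniformly, hence the integral tends to zero. Thus $\Lambda v=0$, and $v=0$ by non-degeneracy. This proves the claim.

By the claim and \eqref{eq:CZ}, we cannot have $\|v_k\|_{W^{2,p}}=1$ and $\|\Lambda_{\Theta_k}v_k\|_{L^p}\to0$. Hence $\|v\|_{W^{2,p}}\leq C_1\|\Lambda_\Theta v\|_{L^p}$ for all $\Theta\in\cS_N$ with $N$ large. Invertibility follows by the continuity method along $t\Theta\in\cS_N$, $0\leq t\leq1$. The last assertion is the claim applied to $v_k=\Lambda_{\Theta_k}^{-1}g_{\Theta_k}$.
\end{proof}

\subsection{From pairs to metrics} \hfill \par

Set $a_1\coloneqq\min\{a_0,\delta/C_0\}$. This constant depends only on $m$.

\begin{lemma} \label{lem:coupled}
For any smooth $a:X\to(0,a_1]$, there is a non-degenerate $c$-pair $(\Psi',\W')$ such that
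$$
\Psi'\in\Psi+\cE \,, \qquad \int_X\W'=\int_X\W \,, \qquad \frac{\vol(\Psi')}{\W'}=e^{-\frac{a^2}{m-1}}\,\frac{\vol(\Psi)}{\W} \,.
$$
\end{lemma}

\begin{proof}
Let $\cB_\varrho$ be the closed ball of radius $\varrho$ in $C^1(X)$. If $\varrho$ is small, then $-(m-1)a^{-2}u\in\cB$ for all $u\in\cB_\varrho$. For large $N$, Proposition \ref{prop:step} provides $\Theta(u)\coloneqq\Theta_N(-(m-1)a^{-2}u)\in\cS_N$, with
\begin{equation} \label{eq:detu}
\log\det(\Id+\Theta(u))=-a^2+(m-1)u \,.
\end{equation}
Consider the map
$$
\cB_\varrho\to C^1(X) \,, \qquad u\mapsto\Lambda_{\Theta(u)}^{-1}\big(g_{\Theta(u)}-\Pi(e^u-1-u)\big) \,.
$$
It is continuous and its image is bounded in $W^{2,p}$. By Lemma \ref{lem:weak}, its values have $C^1$ norm at most $C\varrho^2+o(1)$, with $C$ independent of $\varrho$ and $N$. Choosing first $\varrho$ small and then $N$ large, we get a fixed point $u\in\cB_\varrho\cap W^{2,p}$ by the Schauder Theorem. With $\Theta\coloneqq\Theta(u)$, it satisfies
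\begin{equation} \label{eq:fixed}
m\,\ddb u\wedge(\Psi+\Theta)+\Pi(e^u-1)\,\W=m\Ric(\W)\wedge\Theta \,.
\end{equation}
If $u\in C^{k,1/2}$, then $\Theta\in C^{k,1/2}$ by Proposition \ref{prop:step}(c), and so $u\in C^{k+2,1/2}$ by \eqref{eq:fixed}. Therefore $u$ is smooth and $\Theta\in\cE$.

Set $\Psi'\coloneqq\Psi+\Theta$ and $\W'\coloneqq e^u\W$. Integrating \eqref{eq:fixed} gives $\int_X(e^u-1)\W=0$. Hence $\Pi(e^u-1)=c(e^u-1)$ also when $c=0$, and \eqref{eq:fixed} says that $(\Psi',\W')$ is a $c$-pair. The formula for $\vol(\Psi')$ follows from \eqref{eq:vol} and \eqref{eq:detu}. Non-degeneracy has to be checked only for $c=1$. In that case, the operator of the new pair is $e^{-u}(\Lambda_\Theta+e^u-1)$, which is invertible for small $\varrho$ by Lemma \ref{lem:weak}.
\end{proof}

\begin{prop} \label{prop:reduction}
Let $(\Psi,\W)$ be a non-degenerate $c$-pair, and let $\lambda>0$ be a constant with $\lambda\W<\vol(\Psi)$. Then there is a Hermitian metric $\w$ with $\w^{m-1}\in\Psi+\cE$, $\int_X\w^m=\lambda\int_X\W$ and $\scal(\w)=c/\lambda$.
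\end{prop}

\begin{proof}
Set $F\coloneqq(m-1)\log\big(\vol(\Psi)/(\lambda\W)\big)>0$, and choose an integer $k$ such that $a\coloneqq\sqrt{F/k}\leq a_1$. After $k$ applications of Lemma \ref{lem:coupled}, we obtain a $c$-pair $(\Psi_k,\W_k)$ with $\Psi_k\in\Psi+\cE$, $\int_X\W_k=\int_X\W$ and $\vol(\Psi_k)=\lambda\W_k$. It suffices to take $\w^{m-1}=\Psi_k$.
\end{proof}

\section{Solutions of the decoupled equation} \label{sec:decoupled}

In this section, we construct a non-degenerate pair in every class, and we prove Theorem \ref{thm:a}. We fix a smooth, positive, $\p\bp$-closed form $\Psi_0$ and we write $\Gamma\coloneqq\Gamma(\Psi_0)$.

\subsection{The case of non-positive degree} \hfill \par

Here the form $\Psi_0$ can be kept fixed, and the equation is of the kind solved in \cite{ACS}.

\begin{prop} \label{prop:nonpositive}
If $\Gamma\leq0$, there is a non-degenerate $c$-pair $(\Psi_0,\W)$, where $c$ is the sign of $\Gamma$.
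\end{prop}

\begin{proof}
By \eqref{eq:poisson}, any top degree form of integral $\Gamma$ equals $m\Ric(\W_1)\wedge\Psi_0$ for some volume form $\W_1$. This settles the case $\Gamma=0$. If $\Gamma<0$, choose $\W_1$ with $m\Ric(\W_1)\wedge\Psi_0=-g\,\W_1$ for some function $g>0$. For $\W=e^u\W_1$, Equation \eqref{eq:pair} becomes $m\,\ddb u\wedge\Psi_0=(e^u-g)\W_1$. The constants $\log\min g$ and $\log\max g$ are a subsolution and a supersolution, so a smooth solution exists.
\end{proof}

\subsection{The case of positive degree} \hfill \par

In this case, we change $\Psi_0$ inside its class. The rest of this subsection proves the following

\begin{theorem} \label{thm:positive}
If $\Gamma>0$, there is a non-degenerate $1$-pair $(\Psi,\W)$ with $\Psi\in\Psi_0+\cE$.
\end{theorem}

The local model lives on $\bC\bP^m\supset\bC^m$. With $\w_{\rm FS}\coloneqq\ddb\log(1+|z|^2)$, the forms $\w_{\rm FS}^{m-1}$ and $m(m+1)\w_{\rm FS}^m$ give a $1$-pair. This pair is degenerate in some exceptional dimensions, such as $m=9$. We therefore use the following lemma, which is proved in Appendix \ref{A}.

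\begin{lemma} \label{lem:model}
There is a non-degenerate $1$-pair $(\hat\w^{m-1},\hat\W)$ on $\bC\bP^m$ such that $\hat\w=\ddb\Phi$ on $\bC^m$ for a smooth function $\Phi$ and, for some $R_0>0$,
$$
\Phi=\log(1+|z|^2) \,, \qquad \hat\W=m(m+1)\w_{\rm FS}^m \qquad \text{ on } \{|z|\geq R_0\} \,.
$$
\end{lemma}

The hyperplane at infinity has real codimension two, so it is removable for bounded solutions of linear elliptic equations with smooth coefficients. Hence, setting $\hat\Delta v\coloneqq m\,\ddb v\wedge\hat\w^{m-1}/\hat\W$, any bounded function $v$ on $\bC^m$ satisfies
\begin{equation} \label{eq:liouville}
\hat\Delta v=0 \ \Longrightarrow\ v \text{ is constant} \,, \qquad \hat\Delta v+v=0 \ \Longrightarrow\ v=0 \,.
\end{equation}

\noindent{\it Step 1: the form $\Psi_\e$.} Choose a coordinate ball $U\subset X$ on which $\Psi_0\geq(\ddb|z|^2)^{m-1}$, and a Hermitian metric $\w_*$ on $X$ equal to $\ddb|z|^2$ on $U$. Put $\W_*\coloneqq\w_*^m$. Let $\eta:\bC^m\to[0,1]$ be a cut-off function supported in $\{|z|<1\}$ and equal to $1$ on $\{|z|\leq\frac12\}$. By scaling, there is $b_0>0$ such that
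\begin{equation} \label{eq:b0}
b_0r^2\,\ddb\Big(\eta(z/r)\log\frac{t^2+|z|^2}{r^2}\Big)\geq-\tfrac12\ddb|z|^2 \quad \text{ on } \{\tfrac r2\leq|z|\leq r\} \,, \text{ for all } r>0 \,,\ 0\leq t\leq r \,.
\end{equation}
For small $r$, the set $U$ contains at least $C^{-1}r^{-2m}$ disjoint closed balls of radius $r$, and $r^{-2m}(b_0r^2)^{m-1}\to\infty$ as $r\to0$. Hence we can fix $r>0$, disjoint closed balls $B_1,\dots,B_n\subset U$ of radius $r$, and $b\in(0,b_0r^2]$ such that
\begin{equation} \label{eq:flux}
n\,b^{m-1}\int_{\bC\bP^m}\hat\W=\Gamma \,.
\end{equation}
Let $p_j$ be the center of $B_j$. Set $z_j\coloneqq z-p_j$, $\eta_j\coloneqq\eta(z_j/r)$ and $B_j'\coloneqq\{|z_j|<r/2\}$.

Let $\e_1,\dots,\e_n>0$ be small parameters. From now on, constants do not depend on them. Denote by $\hat\w_j$ and $\hat\W_j$ the pull-backs of $b\,\hat\w$ and $b^{m-1}\hat\W$ under the map $z\mapsto z_j/\e_j$. Then $m\Ric(\hat\W_j)\wedge\hat\w_j^{m-1}=\hat\W_j$. With $\varrho_j^2\coloneqq\e_j^2+|z_j|^2$, comparison with the Fubini-Study metric gives, on $B_j$,
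\begin{equation} \label{eq:sizes}
\hat\w_j\leq C\varrho_j^{-2}\w_* \,, \qquad \pm\Ric(\hat\W_j)\leq C\hat\w_j \,, \qquad C^{-1}\hat\W_j\leq\e_j^2\varrho_j^{-2m-2}\W_*\leq C\hat\W_j \,.
\end{equation}
Define
$$
\w_j\coloneqq\w_*+b\,\ddb\Big(\eta_j\big(\Phi(z_j/\e_j)+\log(\e_j^2/r^2)\big)\Big) \,, \qquad \Psi_\e\coloneqq\Psi_0+\sum_j\big(\w_j^{m-1}-\w_*^{m-1}\big) \,.
$$
We have $\w_j=\w_*+\hat\w_j$ on $B_j'$, and $\w_j\geq\frac12\w_*$ everywhere by \eqref{eq:b0}. Thus $\Psi_\e\geq C^{-1}\w_*^{m-1}$. Since $\w_*$ is closed on $U$, we also have $\Psi_\e\in\Psi_0+\cE$. On $B_j'$,
\begin{equation} \label{eq:compare}
\Psi_\e\geq\w_j^{m-1} \,, \qquad 0\leq\Psi_\e-\hat\w_j^{m-1}\leq C\,\w_*\wedge\w_j^{m-2} \,.
\end{equation}
As the parameters tend to zero, $\Psi_\e$ converges locally smoothly on $X^\circ\coloneqq X\setminus\{p_1,\dots,p_n\}$ to a positive form $\Psi^\circ$.

\begin{lemma} \label{lem:osc}
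There is $C>0$ such that, for all small $\e_1,\dots,\e_n$, any smooth function $w$ with $|\ddb w\wedge\Psi_\e|\leq\w_*\wedge\Psi_\e$ satisfies $\osc w\leq C$.
\end{lemma}

\begin{proof}
Otherwise, along a sequence of parameters tending to zero, there are functions $w_k$ with $\min w_k=0$, $\max w_k=1$ and $|\ddb w_k\wedge\Psi_\e|\leq\delta_k\,\w_*\wedge\Psi_\e$, where $\delta_k\to0$. By interior elliptic estimates, a subsequence converges locally uniformly on $X^\circ$ to a solution $w:X^\circ\to[0,1]$ of $\ddb w\wedge\Psi^\circ=0$.

On $B_j'$, we have $\ddb(\pm w_k+\delta_k|z_j|^2)\wedge\Psi_\e\geq0$. By the maximum principle, the extrema of $w_k$ on the compact set $X\setminus\bigcup_jB_j'$ are within $\delta_kr^2$ of $0$ and $1$. Hence $w$ attains both values on the connected set $X^\circ$, which contradicts the strong maximum principle.
\end{proof}

\noindent{\it Step 2: the volume form $\W_\e$.} Set
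$$
\W^\sharp\coloneqq\exp\Big(\sum_j\eta_j\log\frac{\hat\W_j}{\e_j^2\,\W_*}\Big)\W_* \,, \qquad \mu\coloneqq\sum_j\eta_j\hat\W_j+\gamma\,\W_* \,,
$$
where the constant $\gamma$ is determined by $\int_X\mu=\Gamma$. By \eqref{eq:flux} and \eqref{eq:sizes}, $0<\gamma\leq C\max_j\e_j^2$. We claim that
\begin{equation} \label{eq:error}
|m\Ric(\W^\sharp)\wedge\Psi_\e-\mu|\leq C\,\w_*\wedge\Psi_\e \,.
\end{equation}
Outside the balls $B_j'$, this holds because $\W^\sharp$ converges smoothly to a volume form. On $B_j'$, we have $\W^\sharp=\e_j^{-2}\hat\W_j$, so the form to be estimated is $m\Ric(\hat\W_j)\wedge(\Psi_\e-\hat\w_j^{m-1})-\gamma\W_*$. There, \eqref{eq:error} follows from \eqref{eq:sizes} and \eqref{eq:compare}.

By \eqref{eq:poisson}, there is a unique function $w$ with
$$
m\,\ddb w\wedge\Psi_\e=m\Ric(\W^\sharp)\wedge\Psi_\e-\mu \,, \qquad \int_Xw\,\W_*=0 \,.
$$
It depends continuously on $\e_1,\dots,\e_n$. By \eqref{eq:error} and Lemma \ref{lem:osc}, there is a constant $A_0$ with $|w|\leq2A_0$ for all small values of the parameters. Now take $\e_j=\e\,e^{x_j}$, with $\e>0$ small and $x\in[-A_0,A_0]^n$. By the Brouwer Theorem, the map $x\mapsto\frac12(w(p_1),\dots,w(p_n))$ has a fixed point in this cube. We choose one for each $\e$, and we set
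$$
\W_\e\coloneqq\e^2e^w\W^\sharp \,, \qquad f_\e\coloneqq\frac{\mu}{\W_\e} \,, \qquad \Delta_\e v\coloneqq\frac{m\,\ddb v\wedge\Psi_\e}{\W_\e} \,.
$$
By construction,
\begin{equation} \label{eq:approx}
m\Ric(\W_\e)\wedge\Psi_\e=f_\e\W_\e \ \text{ on } X \,, \qquad \W_\e=e^{w-w(p_j)}\hat\W_j \ \text{ on } B_j' \,.
\end{equation}
We have $\W_\e\geq C^{-1}\e^2\W_*$ on $X$, and the two forms $\W_\e$ and $\e^2\W_*$ are uniformly comparable on each compact subset of $X^\circ$. In particular, $0<f_\e\leq C$.

We say that a family converges {\em on the bubbles} if, for every $j$, it converges locally uniformly on $\bC^m$ in the coordinate $z_j/\e_j$ as $\e\to0$. In these coordinates, $\w_*\to0$ and $\Psi_\e\to b^{m-1}\hat\w^{m-1}$ locally smoothly. By \eqref{eq:error} and interior estimates, the functions $w$ subconverge to bounded solutions of $\hat\Delta v=0$, which are constant by \eqref{eq:liouville}. Therefore
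\begin{equation} \label{eq:bubbles}
\W_\e\to b^{m-1}\hat\W \quad \text{ and } \quad f_\e\to1 \quad \text{ on the bubbles.}
\end{equation}

\noindent{\it Step 3: the linear estimate.} Put $X_R\coloneqq X\setminus\bigcup_j\{|z_j|<R\e_j\}$. We control functions on $X_R$ by a barrier.

\begin{lemma} \label{lem:barrier}
There are $R_1>0$ and, for small $\e$, smooth functions $\zeta_\e$ such that $\Delta_\e\zeta_\e\geq1$ on $X_{R_1}$ and
$$
\sup_{X_R}|\zeta_\e|\leq C\big(R^{-2}+\e^2|\log\e|\big) \quad \text{ for } R\geq R_1 \,.
$$
\end{lemma}

\begin{proof}
Let $y_j\coloneqq\e_j^2/\varrho_j^2$. For $|z_j|\geq R_0\e_j$, the model is the Fubini-Study one, and a direct computation gives
$$
\ddb y_j\geq-b^{-1}y_j\,\hat\w_j \,, \qquad m\,\ddb y_j\wedge\hat\w_j^{m-1}=\frac{1-(m+1)y_j}{m(m+1)}\,\hat\W_j \,.
$$
On this part of $B_j'$, the estimates \eqref{eq:sizes} and \eqref{eq:compare} yield
$$
\ddb y_j\wedge(\Psi_\e-\hat\w_j^{m-1})\geq-Cy_j\,\w_*\wedge\w_j^{m-1}\geq-C\e_j^2\varrho_j^{-2m}\W_*\geq-C\varrho_j^2\,\hat\W_j \,.
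$$
Hence there are constants $R_1\geq R_0$, $r_1\in(0,r/2)$ and $c_1>0$ such that $Y\coloneqq\sum_j\eta_jy_j$ satisfies $\Delta_\e Y\geq c_1$ on the annuli $\{R_1\e_j\leq|z_j|\leq r_1\}$. On $X'\coloneqq X\setminus\bigcup_j\{|z_j|<r_1\}$, the $C^2$ norm of $Y$ is $O(\e^2)$, so $|\Delta_\e Y|\leq C$ there. Moreover, $0\leq Y\leq R^{-2}$ on $X_R$.

Next, set $c_*\coloneqq\Gamma/\int_X\W_*>0$ and let $Z$ solve $m\,\ddb Z\wedge\Psi_\e=c_*\W_*-\mu$, with $\min Z=0$. The function $Z'\coloneqq\log\big(\W_\e/(\e^2\W_*)\big)$ is $O(|\log\e|)$ by \eqref{eq:sizes}, and
$$
m\,\ddb(Z-Z')\wedge\Psi_\e=c_*\W_*-m\Ric(\W_*)\wedge\Psi_\e \,.
$$
Lemma \ref{lem:osc} bounds the oscillation of $Z-Z'$, so $|Z|\leq C|\log\e|$. The function
$$
\Delta_\e(\e^2Z)=c_*\,\frac{\e^2\W_*}{\W_\e}-\e^2f_\e
$$
is at least $-C\e^2$ on $X$, and it is bounded below by a positive constant on $X'$. Therefore $\zeta_\e\coloneqq2c_1^{-1}Y+C'\e^2Z$ has the required properties, for a large constant $C'$ and small $\e$.
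\end{proof}

\begin{lemma} \label{lem:linear}
For small $\e$, the operator $\Delta_\e+1$ is invertible, and its inverse is bounded on $C^0(X)$ uniformly in $\e$. Moreover, $(\Delta_\e+1)^{-1}(f_\e-1)\to0$ uniformly on $X$.
\end{lemma}

\begin{proof}
Along a sequence $\e\to0$, let $v_\e$ be smooth functions such that $|v_\e|+|\Delta_\e v_\e|\leq A$ for some constant $A$, and $(\Delta_\e+1)v_\e\to0$ on the bubbles. We claim that $v_\e\to0$ uniformly on $X$.

By \eqref{eq:bubbles}, interior estimates and \eqref{eq:liouville}, we have $v_\e\to0$ on the bubbles. For $R\geq R_1$, the maximum principle applied to $\pm v_\e+A\zeta_\e$ gives
$$
\sup_{X_R}|v_\e|\leq\sup_{\p X_R}|v_\e|+2A\sup_{X_R}|\zeta_\e| \,.
$$
Thus $\limsup_{\e\to0}\sup_X|v_\e|\leq CAR^{-2}$, and the claim follows by letting $R\to\infty$.

By the claim, we cannot have $\sup|v_\e|=1$ and $\sup|(\Delta_\e+1)v_\e|\to0$. Since $\Delta_\e+1$ has index zero, this proves the first assertion. The second one is the claim applied to $v_\e=(\Delta_\e+1)^{-1}(f_\e-1)$.
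\end{proof}

\noindent{\it Step 4: the exact solution.} By \eqref{eq:approx}, $(\Psi_\e,e^u\W_\e)$ is a $1$-pair if and only if $f_\e-\Delta_\e u=e^u$, that is,
$$
u=(\Delta_\e+1)^{-1}(f_\e-1)-(\Delta_\e+1)^{-1}(e^u-1-u) \,.
$$
By Lemma \ref{lem:linear} and the contraction principle in $C^0(X)$, for small $\e$ there is a solution $u_\e$, with $\sup|u_\e|\to0$. It is smooth by elliptic regularity. The operator $\Lambda$ of this pair is $e^{-u_\e}(\Delta_\e+e^{u_\e})$, which is invertible for small $\e$, again by Lemma \ref{lem:linear}. This proves Theorem \ref{thm:positive}. \qed

\subsection{Proof of Theorem \ref{thm:a}} \hfill \par

Take $\Psi_0=\w_0^{m-1}$ and let $c$ be the sign of $\Gamma$. By Proposition \ref{prop:nonpositive} and Theorem \ref{thm:positive}, there is a non-degenerate $c$-pair $(\Psi,\W)$ with $\Psi\in\Psi_0+\cE$. Integrating \eqref{eq:pair} gives $c\int_X\W=\Gamma$. For small $V$, Proposition \ref{prop:reduction} applies with $\lambda=V/\int_X\W$. It gives a metric $\w$ in the required class, with volume $V$ and $\scal(\w)=c/\lambda=\Gamma/V$. By Remark \ref{rem:sharp}, the K\"ahler metrics in this class, if there are any, all have the same volume. Hence $\w$ is not K\"ahler when $V$ is small enough. \qed

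\section{Complete metrics on non-compact manifolds} \label{sec:noncompact}

Since every compact complex manifold of dimension $m\geq2$ has a Gauduchon metric, Theorem \ref{thm:c} follows from Theorem \ref{thm:a} and from the next result.

\begin{theorem} \label{thm:noncompact}
Every non-compact complex manifold $X$ of dimension $m\geq2$ has a complete Hermitian metric with $\scal=-1$ which is not locally conformally K\"ahler.
\end{theorem}

\begin{proof}
We first construct a complete metric with $\scal\leq-2$. Then we apply the conformal argument of Aviles and McOwen \cite{aviles-mcowen}, used in the Hermitian setting in \cite{yu-1}. \smallskip

\noindent{\it Step 1: the volume form.} Fix a complete Hermitian metric $\w_0$. By a theorem of Greene and Wu, in the form given in \cite[Chapter IX, Theorem 3.5]{demailly}, every connected non-compact Hermitian manifold has a smooth exhaustion function on which $\Delta_{\w_0}$ is positive. Composing it with a rapidly increasing convex function, we find $u\geq0$ such that $\sigma\coloneqq-\Ric(e^u\w_0^m)$ has $\Tr_{\w_0}\sigma\geq4m$. Write $\sigma[W]\coloneqq-\ii\sigma(W,\overline W)$. There is a locally finite cover of $X$ by relatively compact coordinate balls $B_j$, $j\geq1$, each carrying a smooth $(1,0)$-vector field $W_j$ with $\w_0[W_j]=1$ and $\sigma[W_j]>3$.

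Let $\f_j$ be a defining function for $\p B_j$. Let $\chi_j\geq0$ be cut-off functions, with locally finite compact supports, equal to $1$ near $\p B_j$. Set $v_j\coloneqq\delta_j^{1/2}\chi_j(\delta_j^2+\f_j^2)^{1/2}$. The function $t\mapsto(\delta_j^2+t^2)^{1/2}$ is convex and $1$-Lipschitz, and its second derivative at $0$ is $\delta_j^{-1}$. Hence, for small $\delta_j>0$,
$$
0\leq v_j\leq2^{-j} \,, \qquad \ddb v_j\geq-2^{-j}\w_0 \,, \qquad \Delta_{\w_0}v_j>4e^{u+1} \ \text{ on } \p B_j \,.
$$
Put $u'\coloneqq u+\sum_jv_j$ and $\sigma'\coloneqq-\Ric(e^{u'}\w_0^m)$. Then $\sigma'\geq\sigma-\w_0$, and the open set $O\coloneqq\{\Tr_{\w_0}\sigma'>4e^{u'}\}$ contains the closed set $S\coloneqq\bigcup_j\p B_j$. \smallskip

\noindent{\it Step 2: the metric.} For $x\notin S$, set $W(x)\coloneqq W_j(x)$, where $j$ is the least index with $x\in B_j$. This vector field is smooth on $X\setminus S$. Choose a smooth function $\eta:X\to[0,1]$ which vanishes near $S$ and equals $1$ outside $O$. Let $t$ be the smooth positive function defined by $t^{m-1}(t+\eta)=e^{-u'}$. Since $u'\geq0$ and $m\geq2$, we have $\frac12e^{-u'}\leq t\leq1$.

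Let $\w_1$ be the metric whose eigenvalues with respect to $\w_0$ are $(t+\eta)^{-1}$ on $W$ and $t^{-1}$ on $W^\perp$. Near $S$, this means $\w_1=t^{-1}\w_0$, so $\w_1$ is smooth. It is complete because $\w_1\geq\frac12\w_0$. Since $\w_1^m=e^{u'}\w_0^m$, we get
$$
-\scal(\w_1)=t\Tr_{\w_0}\sigma'+\eta\,\sigma'[W] \,.
$$
Both terms are non-negative. The first is at least $2$ on $O$, and the second is at least $2$ outside $O$.

The locally conformally K\"ahler condition imposes non-trivial algebraic relations on the $2$-jet of a metric at a point. Hence, after a $C^2$-small compactly supported perturbation, we may assume that $\w_1$ is complete, is not locally conformally K\"ahler, and has $\scal(\w_1)\leq-1$. \smallskip

\noindent{\it Step 3: the conformal change.} The condition $\scal(e^w\w_1)=-1$ reads
$$
m\Delta_{\w_1}w=e^w+\scal(\w_1) \,.
$$
On a smooth relatively compact domain, $0$ is a subsolution and large constants are supersolutions, so there is a non-negative solution. On a small coordinate ball $\{|z|<r\}$, the function $C-2\log(r^2-|z|^2)$ is a supersolution for large $C$, and it tends to $+\infty$ at the boundary. By the maximum principle, it bounds from above all the solutions defined near the closed ball. Therefore, along an exhaustion of $X$, a subsequence of the solutions converges locally smoothly to a global solution $w\geq0$. The metric $e^w\w_1\geq\w_1$ has all the required properties.
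\end{proof}

\appendix

\section{} \label{A}

In this appendix, we construct the model on $\bC\bP^m$ used in Section \ref{sec:decoupled}.

\subsection{Proof of Lemma \ref{lem:model}} \hfill \par

On $\bC^m\setminus\{0\}$, set $s\coloneqq\log|z|^2$, $\sigma\coloneqq\ddb s$, $\xi\coloneqq\ii\p s\wedge\bp s$ and $\W_0\coloneqq m\,\xi\wedge\sigma^{m-1}$. Primes denote derivatives in $s$. Consider $\hat\w=\ddb\Phi(s)$ and $\hat\W=F(s)\W_0$. With $\nu\coloneqq(\Phi')^{m-1}$ and $k\coloneqq m-F'/F$, we have
$$
\hat\w^{m-1}=\nu\,\sigma^{m-1}+\nu'\,\xi\wedge\sigma^{m-2} \,, \qquad \Ric(\hat\W)=k\,\sigma+k'\xi \,, \qquad m\Ric(\hat\W)\wedge\hat\w^{m-1}=(k\nu)'\,\W_0 \,.
$$
Thus a function $M(s)$ gives a solution of \eqref{eq:pair}, with $c=1$, through
\begin{equation} \label{eq:radial}
F=M' \,, \qquad k=m-M''/M' \,, \qquad \nu=M/k \,.
\end{equation}
In terms of $\tau\coloneqq e^s/(1+e^s)$, the Fubini-Study pair is
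$$
M=(m+1)\tau^m \,, \qquad F=m(m+1)\tau^m(1-\tau) \,, \qquad k=(m+1)\tau \,, \qquad \nu=\tau^{m-1} \,.
$$
Replace $M$ by $M+t\psi$, with $\psi\in C_c^\infty(\bR)$. For small $t$, the functions $F,k,\nu,\nu'$ stay positive. We obtain $1$-pairs on $\bC\bP^m$ which agree with the Fubini-Study one outside a compact subset of $\bC^m\setminus\{0\}$, and we normalize $\Phi$ to be $\log(1+|z|^2)$ near infinity. It remains to choose $\psi$ and $t$ so that the corresponding operator $\Lambda_t$ is injective.

The eigenvalues of $-\Delta_{\w_{\rm FS}}$ are $\ell(\ell+m)$, $\ell\geq0$. The $\ell$-th complex eigenspace $\mathcal H_\ell$ is the irreducible $\fU(m{+}1)$-module given by the harmonic polynomials of bidegree $(\ell,\ell)$ on $\bC^{m+1}$. If $m(m+1)$ is not an eigenvalue, we take $t=0$. Otherwise, $\ker\Lambda_0=\mathcal H_\ell$ with $1\leq\ell<m$.

The operators $\Lambda_t$ are self-adjoint with respect to $\hat\W_t$. Set $q_t(u)\coloneqq-\int\bar u\,\Lambda_tu\,\hat\W_t$, and let a dot denote the derivative at $t=0$. By first order perturbation theory, $\Lambda_t$ is injective for small $t\neq0$ if the Hermitian form $\dot q$ is non-degenerate on $\mathcal H_\ell$. This form is $\fU(m)$-invariant, and $\mathcal H_\ell$ is a multiplicity-free $\fU(m)$-module by the branching rule. So it suffices that $\dot q$ be non-zero on each irreducible summand. Since $\dot q$ is linear in $\psi$ and there are finitely many summands, we only need to find, for each summand, some $\psi$ with this property.

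The $\fU(m)$-module $L^2(S^{2m-1})$ is also multiplicity-free. Hence a summand consists of functions $u=y(s)Y$, where $y$ is fixed and $Y$ ranges in an irreducible space of spherical harmonics, extended to be constant along rays. By the Schur Lemma,
$$
m\,\ddb(yY)\wedge\big(\nu\sigma^{m-1}+\nu'\xi\wedge\sigma^{m-2}\big)=\big((\nu y')'-(A\nu+B\nu')y\big)Y\,\W_0 \,,
$$
where the constants $A,B$ do not depend on $\nu$ and $y$, and are real by self-adjointness. The real and imaginary parts $y_1,y_2$ of $y$ solve the same equation. The constant $\nu(y_1y_2'-y_2y_1')$ tends to zero as $s\to-\infty$, so they are proportional, and we may assume that $y$ is real.

Up to a positive factor,
$$
\dot q(u)=\int_\bR\big(\dot\nu\,G-\dot Fy^2\big)\,{\rm d}s \,, \qquad G\coloneqq(y')^2+Ay^2-B(y^2)' \,.
$$
By \eqref{eq:radial}, we have $\dot F=\psi'$ and $\dot\nu=\psi/k+(\nu/k)(\psi'/F)'$. Integrating by parts, we get
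$$
\dot q(u)=\int_\bR\psi\,E\,{\rm d}s \,, \qquad E\coloneqq\frac Gk+\Big(\frac1F\Big(\frac{\nu G}{k}\Big)'\Big)'+(y^2)' \,.
$$
We have to show that $E$ does not vanish identically.

The function $y^2$ is proportional to the average of $|u|^2$ over spheres. This average is a polynomial of degree at most $2\ell$ in $|z|^2$, divided by $(1+|z|^2)^{2\ell}$. Hence $y^2$ is a polynomial in $\tau$, with leading term $c_0\tau^d$ and $d\leq2\ell<2m$. Moreover $d\geq1$, since otherwise $u$ would be constant along rays, and so constant. As $\frac{\rm d}{{\rm d}s}=\tau(1-\tau)\frac{\rm d}{{\rm d}\tau}$ and $(y')^2=((y^2)')^2/(4y^2)$, both $G$ and $E$ are rational functions of $\tau$. For $\tau\to\infty$, the leading term of $G$ is $\frac14c_0d^2\tau^{d+2}$, and therefore
$$
\lim_{\tau\to\infty}\frac{E}{c_0\,\tau^{d+1}}=\frac{d^2}{4(m+1)}-\frac{(m+d)\,d^3}{4m(m+1)^2}-d<0 \,.
$$
Thus $E$ is a non-zero rational function, and it cannot vanish identically on $0<\tau<1$. \qed

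\end{document}
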